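\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Damping near three dimensional parallel flows]{Linear inviscid damping and an inflection point criterion for three dimensional parallel flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

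\begin{abstract}
We prove linear inviscid damping, with sharp rates and precise asymptotics, for the three dimensional Euler equations near parallel flows $(U(y_1,y_2),0,0)$ without critical points. The flow need not have any transverse symmetry, or be close to one that does. We also extend Rayleigh's inflection point criterion to these flows, and use it to verify our spectral hypothesis. In particular, damping holds unconditionally for the laminar sliding flow between any two nested smooth convex cylinders.
\end{abstract}

\maketitle

\section{Introduction}

The inviscid theory of planar shear flows rests on two classical observations. Rayleigh \cite{Rayleigh} showed that a profile without inflection points carries no growing mode, and Orr \cite{Orr} found that perturbations of the velocity near the Couette flow in fact decay. This decay is now called inviscid damping.

In two dimensions it is well understood. Wei, Zhang and Zhao \cite{WZZ1} proved the optimal linear rates for monotone shear flows, and Jia \cite{Jia} gave another proof which also yields the leading asymptotics. We refer to \cite{WZZ2,IIJ,BCJ} for non-monotone flows, to \cite{BCV} for vortices, and to \cite{BM,IJ,MZ} for the nonlinear problem. Recent developments concern the symmetric dipole \cite{DJ}, compressible shear flows \cite{LZZ} and vortex columns with Coriolis force \cite{MRZ}.

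In three dimensions every field $(U(y_1,y_2),0,0)$ is a steady Euler flow. These flows include the laminar flows in ducts and the streaks whose stability is central to the transition to turbulence \cite{Waleffe}. If $U$ is planar or axisymmetric, the linearized problem separates into ordinary differential equations \cite{Squire,BG}. In general it does not, and the Rayleigh equation is replaced by an elliptic equation which is singular along a curve. This equation has been studied since the work of Hocking \cite{Hocking}, mostly by formal or numerical methods; see \cite{Benney,HH,Deguchi}, and \cite{Li} for some general constraints on growing modes. The closest rigorous decay results that we know of come from the transition problem for the viscous Couette flow \cite{BGM,WZ,CWZ}, where the streak is a small perturbation of a linear profile. We are not aware of a damping theorem, or of a proof of a pointwise stability criterion extending Rayleigh's, for flows far from the separable ones.

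Our first goal is to prove linear inviscid damping for all parallel flows without critical points, under a spectral hypothesis which concerns only finitely many streamwise modes.

The second goal is to describe the solutions for large times. Part of the velocity does not decay in three dimensions. We identify this part, compute the leading term of the decaying component together with the contribution of the walls, and show that the rates cannot be improved.

The third goal is to give a pointwise condition on the Hessian of $U$ which implies the spectral hypothesis and excludes growing modes. For planar flows it is Rayleigh's condition.

\subsection{Equations and the main results}
Let $D$ be a smooth bounded domain in $\R^2$ or in $\R\times(\R/\Z)$ whose boundary consists of two closed curves $\Gamma_0,\Gamma_1$. Thus $D$ is the cross-section of a duct between two cylinders, or of a periodic channel whose walls may be grooved. We assume throughout that $U\in C^\infty(\overline D)$ and
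\begin{equation}\label{mono}
U|_{\Gamma_0}=0,\qquad U|_{\Gamma_1}=1,\qquad \nabla U\neq0\ \text{ in }\overline D.
\end{equation}
The values $0$ and $1$ are a normalization. We write $\Gamma_c=\{U=c\}$. The symbols $\nabla,\Delta$ refer to $y\in D$.

Fix a period $\ell>0$, and let $x\in\T_\ell=\R/\ell\Z$. The Euler equations linearized at $(U,0,0)$, for the velocity $u=(u^x,v)\in\R\times\R^2$, are
\begin{equation}\label{Euler}
\partial_tu+U\partial_xu+(v\cdot\nabla U)\,e_x+\nabla_{x,y}p=0,\qquad \Div_{x,y} u=0,
\end{equation}
with $v$ tangent to $\partial D$. The $x$-average decouples and is explicit: the average of $v$ is constant in time, and that of $u^x$ is affine in time. We assume that it vanishes. The remaining wave numbers form the set $\K=(2\pi/\ell)\Z\setminus\{0\}$.

The component of the velocity across the level surfaces of $U$ is measured by
\[
q:=v\cdot\nabla U,
\]
which vanishes on the walls. From \eqref{Euler} we get $\partial_tq+U\partial_xq=-\nabla U\cdot\nabla p$ and $-\Delta_{x,y}p=2\partial_xq$, with the Neumann condition for $p$. For real $k\neq0$ let $H_k=k^2-\Delta$, and let $G_k$ and $N_k$ be its inverses with Dirichlet and Neumann conditions. The Fourier coefficients in $x$ satisfy $p_k=2ikN_kq_k$ and
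\begin{equation}\label{Lk}
\partial_tq_k+ikL_kq_k=0,\qquad L_kq:=Uq+2\nabla U\cdot\nabla N_kq .
\end{equation}
Since $\nabla U$ is normal to $\partial D$, the operator $L_k$ is bounded on $H^1_0(D)$, and its spectrum always refers to this space.

For $\varphi=N_kq$ we have
\begin{align*}
H_k(Uq)&=UH_kq-2\nabla U\cdot\nabla q-(\Delta U)q,\\
H_k(\nabla U\cdot\nabla\varphi)&=\nabla U\cdot\nabla q-2\nabla^2U:\nabla^2\varphi-\nabla\Delta U\cdot\nabla\varphi .
\end{align*}
The terms $\nabla U\cdot\nabla q$ cancel in $H_kL_kq$. Hence, for $c\in\C$,
\begin{equation}\label{key}
\begin{split}
H_k(L_k-c)q&=(U-c)H_kq-A_kN_kq,\\
A_k\varphi&:=(\Delta U)H_k\varphi+4\nabla^2U:\nabla^2\varphi+2\nabla\Delta U\cdot\nabla\varphi .
\end{split}
\end{equation}
We call a nonzero $q\in H^1_0(D)$ a \emph{neutral mode}, with speed $c\in(0,1)$, if
\begin{equation}\label{neutral}
H_kq=\lim_{\epsilon\to0+}\frac{A_kN_kq}{U-c-i\epsilon}
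\end{equation}
in the sense of distributions. The following hypothesis takes the place of the absence of embedded eigenvalues in \cite{WZZ1,Jia}.

\smallskip
{\sl ({\bf A}) There is no neutral mode for any $k\in\K$.}
\smallskip

By Lemma \ref{LAP} below, neutral modes never exist for large $|k|$. Our main result is as follows.

\begin{theorem}\label{thm1}
Assume \eqref{mono} and {\rm(A)}. Then the spectra of the operators $L_k$, $k\in\K$, outside $[0,1]$ consist of finitely many eigenvalues of finite multiplicity, and are empty for large $|k|$. Let $u$ be a smooth solution of \eqref{Euler} with zero $x$-average and data $u_0$. Assume that the Fourier coefficients of $q_0=v_0\cdot\nabla U$ have zero Riesz projection on these eigenvalues. Then the following statements hold, with norms taken on $\T_\ell\times D$.

(1) We have $\|q(t)\|_{H^2}\approx\|q_0\|_{H^2}$ for all $t\in\R$, and $\int_\R\|q(t)\|_{H^1}^2dt\lesssim\|q_0\|_{H^2}^2$. Moreover,
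\begin{equation}\label{rates}
\langle t\rangle^2\|q(t)\|_{L^2}+\langle t\rangle\|q(t)\|_{H^1}+\langle t\rangle^2\|\nabla_{x,y}p(t)\|_{L^2}\lesssim\|u_0\|_{H^7}.
\end{equation}

(2) There is a divergence free field $u_\infty=(u^x_\infty,v_\infty)\in L^2$ with $v_\infty\cdot\nabla U=0$ such that
\begin{equation}\label{scat}
\big\|u(t,x,y)-u_\infty(x-tU(y),y)\big\|_{L^2}\lesssim\langle t\rangle^{-1}\|u_0\|_{H^7},\qquad t\geq0 .
\end{equation}

(3) There are $\Theta,\Theta_0,\Theta_1\in L^2$ with zero $x$-average such that
\begin{equation}\label{asym}
\lim_{t\to\infty}\big\|t^2q(t,x,y)-\Theta(x-tU(y),y)-\Theta_0(x,y)-\Theta_1(x-t,y)\big\|_{L^2}=0 .
\end{equation}
If $q_0\not\equiv0$, then $\Theta\not\equiv0$, and
\begin{equation}\label{lower}
\liminf_{t\to\infty}t^2\|q(t)\|_{L^2}>0,\qquad \liminf_{t\to\infty}t\,\big\|u(t,x,y)-u_\infty(x-tU(y),y)\big\|_{L^2}>0 .
\end{equation}
\end{theorem}

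To state the criterion, let $n=\nabla U/|\nabla U|$, let $\tau$ be a unit vector orthogonal to $n$, and set $U_{nn}=\nabla^2U(n,n)$ and $U_{\tau\tau}=\nabla^2U(\tau,\tau)$.

\begin{theorem}\label{thm2}
Assume \eqref{mono}, and that at every point of the open set $D$
\begin{equation}\label{R}
|U_{nn}|\geq|U_{\tau\tau}|\qquad\text{and}\qquad U_{nn}\neq U_{\tau\tau}.
\end{equation}
Then for every real $k\neq0$ there is no neutral mode, and $L_k$ has no spectrum outside $[0,1]$. Consequently, statements (1)--(3) of Theorem \ref{thm1} hold for every period $\ell$ and every smooth solution with zero $x$-average.
\end{theorem}

\begin{remark}
Condition \eqref{R} is not perturbative. It holds when $D$ lies between any two nested smooth convex curves and $U$ is harmonic. This is the steady Navier--Stokes flow produced by sliding one cylinder along its axis. Also, every family of level curves allowed by \eqref{mono}, however distorted, carries a flow satisfying \eqref{R}. See Appendix \ref{app}.

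For $U=U(y_1)$, condition \eqref{R} reads $U''\neq0$. For $U=U(r)$ it implies, for all $m$ and $k\neq0$, the condition $\big(rU'/(m^2+k^2r^2)\big)'\neq0$ of Batchelor and Gill \cite{BG}.
\end{remark}

\begin{remark}
If $w$ is divergence free and tangent to the level surfaces of $U$, then $w(x-tU(y),y)$ solves \eqref{Euler} with $p=0$ and does not decay. By \eqref{scat}, these solutions are the only obstruction to the decay of the whole velocity in Theorem \ref{thm1}. The terms $\Theta_0$ and $\Theta_1$ travel with the two walls, like the boundary terms in \cite{Jia}.
\end{remark}

\begin{remark}
The exponent $7$ is chosen for convenience and we do not claim that it is optimal. Flows with critical points, such as pressure driven pipe flows, are not covered, and neither is the nonlinear problem.
\end{remark}

\subsection{Main ideas of the proof}
We follow the strategy of \cite{Jia}. There the resolvent is measured in norms which depend on the spectral parameter and are modelled on its singularities. Singular integrals are handled by integrating by parts against a logarithm, and the terms produced by the walls are extracted explicitly.

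An eigenfunction of $L_k$ corresponds to a solution of
\begin{equation}\label{press}
\Div\frac{\nabla\varphi}{(U-c)^2}=\frac{k^2\varphi}{(U-c)^2},\qquad \partial_n\varphi|_{\partial D}=0 .
\end{equation}
In this form the singular term is not a small or compact perturbation of the Laplacian. We therefore raise the order of the equation. By \eqref{key}, the function $\Phi(c)=N_k(L_k-c)^{-1}q_{0,k}$ satisfies
\begin{equation}\label{fourth}
H_k^2\Phi=\frac{A_k\Phi+H_kq_{0,k}}{U-c},\qquad \partial_n\Phi=H_k\Phi=0\ \text{ on }\partial D .
\end{equation}
There is now only a simple pole, and its numerator has two derivatives fewer than the left hand side. This is the situation of \cite{Jia}, two orders higher and with the critical point replaced by a curve. A quantity equivalent to $q$ serves as the good unknown near the Couette flow in \cite{WZ,CWZ}.

We use $s=U$ as a coordinate and differentiate \eqref{fourth} with $\partial_s+\partial_c$, which commutes with the pole. This derivative, and its counterpart $\partial_s+ikt$ in time, are familiar from \cite{JiaG,WZZhu}. The differentiated equations have singular boundary data, which the adapted norms allow us to compute. In contrast with the planar Rayleigh equation, the term $A_k\Phi$ does not vanish on the walls, so the endpoints $c=0,1$ need a separate argument.

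For Theorem \ref{thm2} we show that a neutral mode annihilates an explicit quadratic form on $\Gamma_c$, which is definite under \eqref{R}. A necessary condition of this kind for neutral modes was obtained through formal asymptotics by Deguchi \cite{Deguchi}. We then lower $k$ continuously from a large value. An eigenvalue could only appear from the real axis, and the limiting absorption principle forbids this. Such continuation arguments are classical in separable problems; see for instance \cite{GS}.

We write $a\lesssim b$ if $a\leq Cb$ with $C$ depending on $D$, $U$, $\ell$ and the indices of the norms, but not on $k$, $c$ or $t$. We write $a\approx b$ if $a\lesssim b\lesssim a$, and $\langle t\rangle=(1+t^2)^{1/2}$.

\section{Boundedness of the singular operators}

The flow of $\nabla U/|\nabla U|^2$, started on $\Gamma_0$, identifies $\overline D$ with $[0,1]\times\T$. We obtain orthogonal coordinates $(s,\theta)$ with $s=U$. Let $h=1/|\nabla U|$, let $J\,ds\,d\theta$ be the area element, and let $\alpha=J/h^2$. Then
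\begin{equation}\label{coord}
\nabla U\cdot\nabla=h^{-2}\partial_s,\qquad \Delta=J^{-1}\big[\partial_s(\alpha\,\partial_s)+\partial_\theta(\alpha^{-1}\partial_\theta)\big].
\end{equation}

Let $k$ be real with $|k|\geq2\pi/\ell$. We often drop the subscript $k$. For $m\geq0$ set
\[
\|f\|_m^2:=\sum_{i\leq m}k^{2(m-i)}\|f\|_{H^i(D)}^2,
\]
and let $\|\cdot\|_{-1}$ be the norm dual to $\|\cdot\|_1$ on $H^1_0(D)$. We also count tangential derivatives, in $D$ and on the level curves:
\[
\|f\|_{m,j}^2:=\sum_{i\leq j}k^{2(j-i)}\|\partial_\theta^if\|_m^2,\qquad |f(s)|_j^2:=\sum_{i\leq j}k^{2(j-i)}\|\partial_\theta^if(s,\cdot)\|_{L^2(\T)}^2 .
\]
An \emph{operator of order $d$} is a polynomial of degree at most $d$ in $(\partial_s,\partial_\theta,k)$ with smooth coefficients. It is bounded from $\|\cdot\|_{m+d,j}$ to $\|\cdot\|_{m,j}$ for $m\geq-1$. Its commutators with $\partial_s$ and $\partial_\theta$ again have order $d$. Both $H$ and $A$ have order $2$.

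We use the standard elliptic estimates with a parameter \cite{AV}:
\begin{equation}\label{ell}
\|Gg\|_{m+2}\lesssim\|g\|_m\quad(m\geq-1),\qquad \|Ng\|_{m+2}\lesssim\|g\|_m\quad(m\geq0).
\end{equation}
Given functions $a,b$ on $D$, we also need the problem $H^2Y=g$, with $\partial_sY=a$ and $HY=b$ on $\partial D$. It is solved by a Dirichlet problem for $HY$ followed by a Neumann problem for $Y$. Its unique solution in $H^3$ satisfies
\begin{equation}\label{ell2}
\|Y\|_3\lesssim\|g\|_{-1}+\|a\|_2+\|b\|_1 .
\end{equation}

For $c\notin[0,1]$ define
\[
M_cf:=\frac{f}{U-c},\qquad S_{k,c}:=G_kM_cA_kN_k .
\]

\begin{lemma}\label{Mc}
The operators $M_c:H^1(D)\to H^{-1}(D)$ extend continuously in norm to each of the closed half planes $\pm\Im c\geq0$. The extended operators are compact, and the two extensions agree at real $c\notin(0,1)$. Moreover,
\begin{equation}\label{Mbound}
\|M_cf\|_{-1}\lesssim\frac{|k|^{-1/2}}{1+|c|}\|f\|_1,\qquad \|(M_c-M_{c'})f\|_{-1}\lesssim|c-c'|^{1/2}\|f\|_1,
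\end{equation}
where in the second bound $c,c'$ lie in the same closed half plane and $|c|,|c'|\leq3$. The corresponding statements hold for $S_{k,c}$ on $H^1_0(D)$ with the norm $\|\cdot\|_1$.
\end{lemma}

\begin{proof}
For $|c|\geq2$ the first bound is immediate, so let $|c|\leq3$. Take $\psi\in H^1_0(D)$ and set $g(s)=\int_\T Jf\psi\,d\theta$. We have
\[
\sup_s|f(s)|_0^2\lesssim\|f\|_0^2+\|f\|_0\|\partial_sf\|_0\lesssim|k|^{-1}\|f\|_1^2,
\]
and similarly for $\psi$. Hence $g\in H^1_0(0,1)$ and $\|g'\|_{L^2}\lesssim|k|^{-1/2}\|f\|_1\|\psi\|_1$. Integration by parts gives
\begin{equation}\label{ibp}
\int_D(M_cf)\,\psi\,dy=-\int_0^1g'(s)\log(s-c)\,ds .
\end{equation}

In each closed half plane take the branch of the logarithm which is the limit of the principal branch. Then $\|\log(s-c)\|_{L^2(0,1)}\lesssim1$, and with $\delta=|c-c'|$,
\[
\|\log(s-c)-\log(s-c')\|_{L^2(0,1)}^2\lesssim\delta .
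\]
Indeed, where $|s-c|\geq2\delta$ the difference is at most $2\delta/|s-c|$. On the remaining set we write it as $\log\frac{s-c}\delta-\log\frac{s-c'}\delta$ and rescale. This proves \eqref{Mbound} and gives the extensions.

At real $c\notin(0,1)$ the two logarithms differ by a constant on $(0,1)$, which does not contribute to \eqref{ibp}. For $c\notin[0,1]$ the operator $M_c$ factors through $L^2$ and is compact, so its norm limits are compact too. The claims on $S_{k,c}$ follow from \eqref{ell}.
\end{proof}

We now introduce the norms adapted to the singularity, on the model of \cite[Section 2]{Jia}. For $c\notin[0,1]$ with $|c|\leq3$, set
\begin{align*}
\|g\|_{\YY^j_c}&:=\inf\Big\{\|F\|_{1,j}+\|r\|_{0,j}:\ g=\frac{F}{s-c}+r\Big\},\\
\|Y\|_{\ZZ^j_c}&:=\|Y\|_{3,j+1}+\|\partial_s^4Y\|_{\YY^j_c}.
\end{align*}
The size of $Y$ on the walls is measured by
\[
[Y]_j:=\sum_{\sigma\in\{0,1\}}\sum_{i=0}^3|\partial_s^iY(\sigma)|_{j+3-i},
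\]
and we set $\Lambda(c):=1+\big|\log|c|\big|+\big|\log|1-c|\big|$.

An operator $B$ of order $4$ is called \emph{reduced} if it does not contain $\partial_s^4$. In that case
\begin{equation}\label{red}
\|BY\|_{0,j}\lesssim\|Y\|_{3,j+1},\qquad |BY(\sigma)|_j\lesssim[Y]_{j+1}\quad\text{for }\sigma\in\{0,1\}.
\end{equation}
By \eqref{coord}, the operator $H^2-h^{-4}\partial_s^4$ is reduced. Hence there is a reduced operator $B_0$ with
\begin{equation}\label{B0}
-H\partial_s^2=h^2H^2+B_0 .
\end{equation}

\begin{lemma}\label{trace}
Let $Y\in C^\infty(\overline D)$, and let $B$ be a fixed operator of order $4$. Then, uniformly in $c$,
\begin{equation}\label{ZY}
\|BY\|_{\YY^j_c}\lesssim\|Y\|_{\ZZ^j_c}\lesssim\|Y\|_{3,j+1}+\|H^2Y\|_{\YY^j_c},
\end{equation}
and
\begin{equation}\label{tr}
[Y]_j\lesssim\Lambda(c)\,\|Y\|_{\ZZ^j_c}.
\end{equation}
\end{lemma}

\begin{proof}
Multiplication by a smooth function is bounded on $\YY^j_c$, so \eqref{ZY} follows from \eqref{red}.

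For $i\leq2$, the Sobolev inequality in $s$ gives $\sup_s|\partial_s^iY(s)|_{j+3-i}\lesssim\|Y\|_{3,j+1}$. For $i=3$, write $\partial_s^4Y=F/(s-c)+r$ and set
\[
Z:=\partial_s^3Y-F\log(s-c),\qquad\text{so that}\qquad\partial_sZ=r-(\partial_sF)\log(s-c).
\]
The logarithm is bounded in $L^2(0,1)$. Therefore
\[
\sup_s|Z(s)|_j\leq\int_0^1\big(|Z(s)|_j+|\partial_sZ(s)|_j\big)\,ds\lesssim\|Y\|_{3,j}+\|F\|_{1,j}+\|r\|_{0,j}.
\]
Since $\sup_s|F(s)|_j\lesssim\|F\|_{1,j}$, evaluating at $s=0,1$ proves \eqref{tr}.
\end{proof}

Finally we record a smoothing estimate for the free transport. Let $\|\cdot\|_*$ be the norm dual to $\|\cdot\|_1$ on all of $H^1(D)$, so that $\|\cdot\|_{-1}\leq\|\cdot\|_*$.

\begin{lemma}\label{free}
For $g\in L^2(D)$ we have $\int_\R\|e^{-iktU}g\|_*^2\,dt\lesssim k^{-2}\|g\|_0^2$.
\end{lemma}

\begin{proof}
Extend $Jg$ by zero to $s\in\R$, and let $\hat g(\eta,\theta)$ be its Fourier transform in $s$. Extending the test functions by reflection and cutoff, we find
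\[
\|e^{-iktU}g\|_*^2\lesssim\int_\T\int_\R\frac{|\hat g(\eta+kt,\theta)|^2}{k^2+\eta^2}\,d\eta\,d\theta .
\]
It remains to integrate in $t$, and then in $\eta$.
\end{proof}

\section{The limiting absorption principle}

For real $c$ we denote by $S_{k,c}^\pm$ the boundary values from $\pm\Im c>0$. Neutral modes are the nonzero elements of the kernel of $I-S^+_{k,c}$ with $c\in(0,1)$. Complex conjugation exchanges the two signs. We begin with these kernels.

\begin{lemma}\label{modes}
Let $k\neq0$ and $c$ be real, let $0\neq q\in H^1_0(D)$ satisfy $q=S^+_{k,c}q$, and set $\varphi=N_kq$. Then $c\in(0,1)$, the function $\varphi$ does not vanish identically on $\Gamma_c$, and
\begin{equation}\label{flux}
\int_{\Gamma_c}\Big[(U_{nn}+U_{\tau\tau})\,|\partial_\tau\varphi|^2+k^2(U_{nn}-U_{\tau\tau})\,|\varphi|^2\Big]\frac{dl}{|\nabla U|^3}=0 ,
\end{equation}
where $dl$ is arc length.
\end{lemma}

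\begin{proof}
We have $\varphi\in H^3$ and $(U-c)Hq=A\varphi$. By \eqref{key}, $(L-c)q$ is an element of $H^1_0$ annihilated by $H$, so it is zero. In other words
\begin{equation}\label{ds}
\partial_s\varphi=-\tfrac12(s-c)h^2q ,
\end{equation}
and \eqref{press} holds away from $\Gamma_c$.

{\bf Step 1.} We show that $c\in[0,1]$ and that $\varphi\not\equiv0$ on $\Gamma_c$. If $c\notin[0,1]$, multiplying \eqref{press} by $\overline\varphi$ and integrating gives $\varphi=0$, a contradiction.

Suppose that $c\in[0,1]$ and $\varphi=0$ on $\Gamma_c$. By \eqref{ds}, the $L^2(\T)$ norms of $\partial_s\varphi(s)$ and $\varphi(s)$ are $O(|s-c|)$ and $O(|s-c|^2)$. Multiply \eqref{press} by $\overline\varphi$ and integrate over $\{|U-c|>\delta\}$. The walls do not contribute, and the curves $s=c\pm\delta$ contribute $O(\delta)$. Thus
\[
\int_{|U-c|>\delta}\frac{|\nabla\varphi|^2+k^2|\varphi|^2}{(U-c)^2}\,dy=O(\delta),
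\]
and again $\varphi=0$.

{\bf Step 2.} We exclude $c\in\{0,1\}$. In this case $q=0$ on $\Gamma_c$. By \eqref{ds} and Hardy's inequality, $\partial_s^2\varphi/(s-c)\in L^2$. So the $H^1$ function $\partial_s^2\varphi$ has zero trace on $\Gamma_c$, as does $\partial_s\varphi$. The trace of the equation $H\varphi=q$ then reads
\[
k^2J\varphi-\partial_\theta(\alpha^{-1}\partial_\theta\varphi)=0\qquad\text{on }\Gamma_c .
\]
This forces $\varphi=0$ on $\Gamma_c$, contrary to Step 1.

{\bf Step 3.} We prove \eqref{flux}. Set $c_\epsilon=c+i\epsilon$, $q_\epsilon=S_{k,c_\epsilon}q$ and $\varphi_\epsilon=Nq_\epsilon$. By Lemma \ref{Mc}, $\varphi_\epsilon\to\varphi$ in $H^3$ as $\epsilon\to0+$. By \eqref{key}, the function $r_\epsilon=(L-c_\epsilon)q_\epsilon\in H^1_0$ satisfies $Hr_\epsilon=A(\varphi-\varphi_\epsilon)$. Hence $r_\epsilon\to0$ in $H^3$. Next,
\[
-\Div\frac{\nabla\varphi_\epsilon}{(U-c_\epsilon)^2}+\frac{k^2\varphi_\epsilon}{(U-c_\epsilon)^2}=\frac{r_\epsilon}{(U-c_\epsilon)^3}.
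\]
Multiplying by $\overline{\varphi_\epsilon}$ and integrating, we obtain
\begin{equation}\label{EF}
\int_0^1\frac{E_\epsilon(s)}{(s-c_\epsilon)^2}\,ds=\int_0^1\frac{F_\epsilon(s)}{(s-c_\epsilon)^3}\,ds,
\end{equation}
where
\[
E_\epsilon=\int_\T\Big(\alpha|\partial_s\varphi_\epsilon|^2+\alpha^{-1}|\partial_\theta\varphi_\epsilon|^2+k^2J|\varphi_\epsilon|^2\Big)d\theta,\qquad F_\epsilon=\int_\T Jr_\epsilon\overline{\varphi_\epsilon}\,d\theta .
\]

Since $H^2(D)$ and $H^3(D)$ are algebras, $F_\epsilon\to0$ in $H^3(0,1)$, and $E_\epsilon\to E$ in $H^2(0,1)$, where $E$ is the same expression formed with $\varphi$. As $c\in(0,1)$ is fixed, $d$ integrations by parts show that $F\mapsto\int_0^1F(s-c_\epsilon)^{-d}ds$ is bounded on $H^d(0,1)$, uniformly in $\epsilon$. So the right hand side of \eqref{EF} tends to zero, and $E_\epsilon$ may be replaced by $E$ on the left. The function $E$ is real, and
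\[
\Im\int_0^1\frac{E(s)\,ds}{(s-c_\epsilon)^2}=\Im\int_0^1\frac{E'(s)\,ds}{s-c_\epsilon}+O(\epsilon)\longrightarrow\pi E'(c).
\]
Hence $E'(c)=0$.

By \eqref{ds}, both $\partial_s\varphi$ and $\partial_\theta\partial_s\varphi$ vanish on $\Gamma_c$. Therefore
\[
0=E'(c)=\int_\T\Big(\partial_s(\alpha^{-1})\,|\partial_\theta\varphi|^2+k^2\,\partial_sJ\,|\varphi|^2\Big)(c,\theta)\,d\theta .
\]
From \eqref{coord} we have $\partial_s\alpha=J\Delta U$. Also
\[
\frac{\partial_sJ}J=\Div\frac{\nabla U}{|\nabla U|^2}=h^2(U_{\tau\tau}-U_{nn}).
\]
Finally, $|\partial_\theta\varphi|=h\alpha|\partial_\tau\varphi|$ and $J\,d\theta=h\,dl$. Substituting these relations gives \eqref{flux}.
\end{proof}

\begin{lemma}\label{LAP}
(i) For $c\notin[0,1]$, the operator $L_k-c$ is invertible if and only if $I-S_{k,c}$ is, and then
\begin{equation}\label{res}
(L_k-c)^{-1}=(I-S_{k,c})^{-1}G_kM_cH_k .
\end{equation}
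The spectrum of $L_k$ outside $[0,1]$ consists of isolated eigenvalues of finite multiplicity. For large $|k|$ there are no such eigenvalues and no neutral modes.

(ii) If {\rm(A)} holds, there is $\epsilon_0\in(0,1)$ such that $I-S_{k,c}$ is invertible, with
\begin{equation}\label{inv}
\|(I-S_{k,c})^{-1}q\|_1\lesssim\|q\|_1,
\end{equation}
for all $k\in\K$ and $|\Im c|\leq\epsilon_0$. For real $c$ this applies to both boundary values. In particular, each $L_k$ has only finitely many eigenvalues outside $[0,1]$.
\end{lemma}

\begin{proof}
By \eqref{key}, $L-c=G\,(U-c)\,H\,(I-S_{k,c})$. Multiplication by $U-c$ is an automorphism of $H^{-1}$, which gives \eqref{res}. It also shows that $L-c$ is Fredholm of index zero on the connected set $\C\setminus[0,1]$. The description of the spectrum follows from the analytic Fredholm theorem. By \eqref{Mbound}, $\|S_{k,c}\|\leq1/2$ when $|k|$ or $|c|$ is large. This completes the proof of (i).

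For (ii), it remains to consider finitely many $k$ and a bounded set of $c$. By (A) and Lemma \ref{modes}, the operators $I-S^\pm_{k,c}$ are injective for all real $c$. They are invertible because $S^\pm_{k,c}$ is compact. Norm continuity in each closed half plane now gives \eqref{inv}. The eigenvalues outside $[0,1]$ are isolated and lie in the compact set $\{|c|\leq\|L_k\|,\ |\Im c|\geq\epsilon_0\}$, so they are finite in number.
\end{proof}

From now until the end of the proof of Theorem \ref{thm1} we assume (A), and we set
\[
\OO:=\{c\in\C:\ 0<\dist(c,[0,1])<\epsilon_0\}.
\]
We shall apply \eqref{inv} to the boundary value problem
\begin{equation}\label{BVP}
H^2Y=\frac{AY+f}{s-c}+g\ \text{ in }D,\qquad \partial_sY=a,\quad HY=b\ \text{ on }\partial D .
\end{equation}

\begin{lemma}\label{est}
Let $k\in\K$, $c\in\OO$ and $f,g,a,b\in C^\infty(\overline D)$. Then \eqref{BVP} has a unique solution $Y\in H^3$. It is smooth, and for $j\geq0$
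\begin{equation}\label{est1}
\|Y\|_{3,j}\lesssim\|f\|_{1,j}+\|g\|_{-1,j}+\|a\|_{2,j}+\|b\|_{1,j}.
\end{equation}
The last two terms may be replaced by $\sum_{\sigma\in\{0,1\}}\big(|a(\sigma)|_{j+2}+|b(\sigma)|_{j+1}\big)$.
\end{lemma}

\begin{proof}
Let $Y_0$ solve $H^2Y_0=g$ with the given boundary conditions. Then $Y$ solves \eqref{BVP} if and only if
\begin{equation}\label{formula}
Y=Y_0+N(I-S_{k,c})^{-1}GM_c(AY_0+f).
\end{equation}
So \eqref{est1} with $j=0$ follows from \eqref{ell}, \eqref{ell2}, \eqref{Mbound} and \eqref{inv}. Smoothness follows from elliptic regularity, since $c\notin[0,1]$.

The function $\partial_\theta Y$ solves \eqref{BVP} with the data
\[
\partial_\theta f+[\partial_\theta,A]Y,\qquad \partial_\theta g+[H^2,\partial_\theta]Y,\qquad \partial_\theta a,\qquad \partial_\theta b+[H,\partial_\theta]Y .
\]
The three commutators are bounded by $C\|Y\|_{3,j-1}$ in the norms $\|\cdot\|_{1,j-1}$, $\|\cdot\|_{-1,j-1}$ and $\|\cdot\|_{1,j-1}$ respectively. Since $\|Y\|_{3,j}\approx\|\partial_\theta Y\|_{3,j-1}+|k|\,\|Y\|_{3,j-1}$, the bound \eqref{est1} follows by induction on $j$.

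For the last claim, replace $a$ by $(1-s)a(0,\theta)+s\,a(1,\theta)$, and do the same with $b$.
\end{proof}

\section{Regularity of the resolvent}

Fix $k\in\K$ and a smooth function $q_0$ on $\overline D$ which vanishes on $\partial D$. In this section we normalize $\|q_0\|_7=1$. For $c\in\OO$ set
\[
w_0:=Hq_0,\qquad \Phi(c):=N(L-c)^{-1}q_0 .
\]
The function $Q=(L-c)^{-1}q_0$ satisfies $Q=(q_0-2\nabla U\cdot\nabla NQ)/(U-c)$. Iterating this identity shows that $\Phi$ is holomorphic on $\OO$ with values in every $H^m(D)$. This justifies the differentiations below. Define
\[
\DD:=\partial_s+\partial_c,\qquad \Phi_1:=\DD\Phi,\qquad \Phi_2:=\DD^2\Phi .
\]
Since $\DD(s-c)=0$, if $Y$ satisfies the differential equation in \eqref{BVP}, then $\DD Y$ satisfies it with $(f,g)$ replaced by
\begin{equation}\label{comm}
\big(\DD f+[\partial_s,A]Y,\ \ \DD g+[H^2,\partial_s]Y\big).
\end{equation}

We first treat $\Phi$ and $\Phi_1$.

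\begin{lemma}\label{first}
For $c\in\OO$ we have
\begin{equation}\label{P0}
\|\Phi\|_{3,4}\lesssim1,\qquad[\Phi]_3\lesssim\Lambda(c),
\end{equation}
and
\begin{equation}\label{P1}
\|\Phi_1\|_{3,2}\lesssim\Lambda(c),\qquad[\Phi_1]_1\lesssim\Lambda(c)^2 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{fourth}, $\Phi$ solves \eqref{BVP} with $f=w_0$ and $g=a=b=0$. Since $\|w_0\|_{1,4}\lesssim1$, Lemma \ref{est} gives the first bound in \eqref{P0}. By \eqref{ZY} and the equation,
\begin{equation}\label{PZ}
\|\Phi\|_{\ZZ^3_c}\lesssim\|\Phi\|_{3,4}+\|A\Phi+w_0\|_{1,3}\lesssim1 .
\end{equation}
The second bound in \eqref{P0} now follows from \eqref{tr}.

The function $\partial_c\Phi$ satisfies the homogeneous boundary conditions. By \eqref{comm}, $\Phi_1$ therefore solves \eqref{BVP} with
\[
f_1=\partial_sw_0+[\partial_s,A]\Phi,\qquad g_1=[H^2,\partial_s]\Phi,\qquad a_1=\partial_s^2\Phi,\qquad b_1=H\partial_s\Phi .
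\]
By \eqref{P0}, for $\sigma\in\{0,1\}$,
\[
\|f_1\|_{1,2}+\|g_1\|_{-1,2}\lesssim1,\qquad |a_1(\sigma)|_4+|b_1(\sigma)|_3\lesssim[\Phi]_3\lesssim\Lambda(c).
\]
Lemma \ref{est} with $j=2$ gives the first bound in \eqref{P1}.

By \eqref{ZY} and \eqref{PZ}, $\|g_1\|_{\YY^1_c}\lesssim1$. Using \eqref{ZY} again,
\[
\|\Phi_1\|_{\ZZ^1_c}\lesssim\|\Phi_1\|_{3,2}+\|A\Phi_1+f_1\|_{1,1}+\|g_1\|_{\YY^1_c}\lesssim\Lambda(c).
\]
The second bound in \eqref{P1} follows from \eqref{tr}.
\end{proof}

The second derivative has a pole at each end of the spectrum, and we extract it.

\begin{lemma}\label{second}
There are $\Psi_0,\Psi_1\in H^3(D)$, independent of $c$, with $\|\Psi_\sigma\|_3\lesssim1$ and
\begin{equation}\label{P2}
\Big\|\Phi_2(c)-\sum_{\sigma\in\{0,1\}}\frac{\Psi_\sigma}{\sigma-c}\Big\|_3\lesssim|c|^{-1/2}+|1-c|^{-1/2},\qquad c\in\OO .
\end{equation}
\end{lemma}

\begin{proof}
{\bf Step 1.} We find the problem solved by $\Phi_2$. By \eqref{comm}, it satisfies the equation in \eqref{BVP} with data $f_2,g_2$ of the following form. The function $f_2-\partial_s^2w_0$ is a sum of operators of order $2$ applied to $\Phi$ and $\Phi_1$, and $g_2$ is a sum of operators of order $4$ applied to them. By Lemma \ref{first},
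\[
\|f_2\|_1+\|g_2\|_{-1}\lesssim\Lambda(c).
\]

For the boundary data, write $\Phi_2=\partial_c^2\Phi+2\partial_s\Phi_1-\partial_s^2\Phi$. The first term satisfies the homogeneous conditions. Using \eqref{B0} and \eqref{fourth}, we get on $\partial D$
\[
\partial_s\Phi_2=a_2,\qquad H\Phi_2=b_2+\frac{h^2(A\Phi+w_0)}{s-c},
\]
where $a_2=2\partial_s^2\Phi_1-\partial_s^3\Phi$ and $b_2=2H\partial_s\Phi_1+B_0\Phi$. By \eqref{red} and Lemma \ref{first},
\[
|a_2(\sigma)|_2+|b_2(\sigma)|_1\lesssim[\Phi_1]_1+[\Phi]_2\lesssim\Lambda(c)^2 .
\]

Let $\chi_0=1-s$ and $\chi_1=s$. Let $\Psi_\sigma(c)$ solve \eqref{BVP} with $f=g=a=0$ and
\[
b=\beta_\sigma(c):=\chi_\sigma h^2\big(A\Phi(c)+w_0\big).
\]
Then $\Phi_2-\sum_\sigma\Psi_\sigma(c)/(\sigma-c)$ solves \eqref{BVP} with data $f_2,g_2,a_2,b_2$. Lemma \ref{est} gives
\begin{equation}\label{P2a}
\Big\|\Phi_2(c)-\sum_{\sigma}\frac{\Psi_\sigma(c)}{\sigma-c}\Big\|_3\lesssim\Lambda(c)^2 .
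\end{equation}

{\bf Step 2.} We freeze the residues. By \eqref{res} and \eqref{formula},
\begin{align*}
\Phi(c)&=N(I-S_{k,c})^{-1}GM_cw_0,\\
\Psi_\sigma(c)&=Y_\sigma(c)+N(I-S_{k,c})^{-1}GM_cAY_\sigma(c).
\end{align*}
Here $Y_\sigma(c)$ solves $H^2Y=0$, with $\partial_sY=0$ and $HY=\beta_\sigma(c)$ on $\partial D$.

By Lemmas \ref{Mc} and \ref{LAP}, the operators $M_c$ and $(I-S_{k,c})^{-1}$ are uniformly bounded. Each has a single limit as $c\to\sigma$, and differs from it by $O(|c-\sigma|^{1/2})$ in norm, uniformly in $k$. The same is then true, in turn, of $\Phi(c)$ in $\|\cdot\|_3$, of $\beta_\sigma(c)$ in $\|\cdot\|_1$, and, by \eqref{ell2}, of $Y_\sigma(c)$ and $\Psi_\sigma(c)$ in $\|\cdot\|_3$. Set $\Psi_\sigma:=\lim_{c\to\sigma}\Psi_\sigma(c)$. Then $\|\Psi_\sigma\|_3\lesssim1$, and \eqref{P2} follows from \eqref{P2a}.
\end{proof}

\section{Proof of the main theorems}

Fix $k\in\K$. Let $q_0$ be smooth, vanish on $\partial D$, and have zero Riesz projection on the eigenvalues of $L_k$ outside $[0,1]$. Set
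\[
q(t)=e^{-iktL}q_0,\qquad \varphi(t)=Nq(t),\qquad w(t)=Hq(t).
\]
We first prove bounds without loss of derivatives, by the smoothing argument of Kato \cite{Kato}.

\begin{lemma}\label{bounded}
We have
\begin{equation}\label{kato}
\int_\R\|q(t)\|_1^2\,dt\lesssim k^{-2}\|w_0\|_0^2,\qquad \|w(t)\|_0\approx\|w_0\|_0\quad\text{for all }t\in\R.
\end{equation}
The limit $w_\infty=\lim_{t\to\infty}e^{iktU}w(t)$ exists in $L^2$, and $\|w_\infty\|_0\approx\|w_0\|_0$.
\end{lemma}

\begin{proof}
Consider $k>0$ and $t>0$. The other cases are the same, with the lower half plane in place of the upper one when $kt<0$.

On the invariant subspace containing $q_0$, the bounded operator $L$ has its spectrum in $[0,1]$. So $q(t)$ grows slower than any exponential, and for $\Im c=\epsilon\in(0,\epsilon_0)$,
\[
ik\int_0^\infty e^{ikct}q(t)\,dt=(L-c)^{-1}q_0,\qquad ik\int_0^\infty e^{ikct}e^{-iktU}w_0\,dt=M_cw_0 .
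\]
By \eqref{res} and \eqref{inv}, $\|(L-c)^{-1}q_0\|_1\lesssim\|M_cw_0\|_{-1}$ on this line. Plancherel's theorem and Lemma \ref{free} give
\[
\int_0^\infty e^{-2k\epsilon t}\|q(t)\|_1^2\,dt\lesssim\int_0^\infty\|e^{-iktU}w_0\|_{-1}^2\,dt\lesssim k^{-2}\|w_0\|_0^2 .
\]
Letting $\epsilon\to0$ proves the first bound.

By \eqref{key}, $\partial_t(e^{iktU}w)=ik\,e^{iktU}A\varphi$. We pair this identity with $g\in L^2$, and use Lemma \ref{free} and $\|A\varphi\|_1\lesssim\|q\|_1$. For $t_1<t_2$ we obtain
\[
\big\|e^{ikt_2U}w(t_2)-e^{ikt_1U}w(t_1)\big\|_0\lesssim\Big(\int_{t_1}^{t_2}\|q(t)\|_1^2\,dt\Big)^{1/2}.
\]
Hence $\|w(t)\|_0\lesssim\|w_0\|_0$, and $w_\infty$ exists. The function $q(t)$ satisfies the same assumptions as $q_0$. Applying the upper bound to it, in the opposite time direction, gives $\|w_0\|_0\lesssim\|w(t)\|_0$.
\end{proof}

\begin{lemma}\label{decay}
We have
\begin{equation}\label{dec}
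\langle kt\rangle^2\|q(t)\|_0+\langle kt\rangle\|q(t)\|_1\lesssim\|q_0\|_7 .
\end{equation}
Moreover, there are $\Psi_0,\Psi_1$ with $\|\Psi_\sigma\|_3\lesssim\|q_0\|_7$ such that
\begin{equation}\label{asymk}
\lim_{t\to\infty}\Big\|(kt)^2q(t)-e^{-iktU}h^2w_\infty+\sum_{\sigma\in\{0,1\}}e^{-ik\sigma t}H\Psi_\sigma\Big\|_0=0 .
\end{equation}
\end{lemma}

\begin{proof}
Normalize $\|q_0\|_7=1$, and let $\Psi_\sigma$ be given by Lemma \ref{second}. For $\epsilon\in(0,\epsilon_0)$, let $\gamma_\epsilon$ be the positively oriented curve $\dist(c,[0,1])=\epsilon$.

{\bf Step 1.} Let $F$ be holomorphic on $\OO$ with values in a Hilbert space, and suppose that $\|F(c)\|\leq|c|^{-1/2}+|1-c|^{-1/2}$. We claim that
\[
I(t):=\oint_{\gamma_\epsilon}e^{-ikct}F(c)\,dc
\]
is bounded by an absolute constant and tends to zero as $t\to\infty$.

The integral does not depend on $\epsilon$, so we let $\epsilon\to0$ with $t$ fixed. The two semicircles contribute $O(\epsilon^{1/2})$. By Fatou's theorem, $F(\lambda\pm i\epsilon)$ converges in norm for almost every $\lambda\in(0,1)$. Dominated convergence gives
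\[
I(t)=\int_0^1e^{-ik\lambda t}\big[F(\lambda-i0)-F(\lambda+i0)\big]\,d\lambda ,
\]
with an integrand bounded by $2\lambda^{-1/2}+2(1-\lambda)^{-1/2}$. The claim follows from the Riemann--Lebesgue lemma.

{\bf Step 2.} By the assumption on $q_0$,
\[
\varphi(t)=-\frac1{2\pi i}\oint_{\gamma_\epsilon}e^{-ikct}\Phi(c)\,dc .
\]
Let $X=\partial_s+ikt$. Integrating by parts in $c$, we get
\[
X^m\varphi(t)=-\frac1{2\pi i}\oint_{\gamma_\epsilon}e^{-ikct}\Phi_m(c)\,dc,\qquad m\in\{1,2\}.
\]
We apply Step 1 with the bounds \eqref{P0}, \eqref{P1} and \eqref{P2}, and evaluate the poles by residues. It follows that the three quantities
\begin{equation}\label{three}
\|\varphi(t)\|_{3,1},\qquad\|X\varphi(t)\|_3,\qquad\Big\|X^2\varphi(t)-\sum_\sigma e^{-ik\sigma t}\Psi_\sigma\Big\|_3
\end{equation}
are bounded uniformly in $k$ and $t$, and tend to zero as $t\to\infty$.

{\bf Step 3.} By \eqref{ell} and Lemma \ref{bounded}, $\|\varphi(t)\|_4\lesssim\|q(t)\|_2\lesssim\|w(t)\|_0\lesssim1$. This gives \eqref{dec} for $|kt|\leq1$. Since $ikt=X-\partial_s$,
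\[
|kt|\,\|q\|_1\lesssim|kt|\,\|\varphi\|_3\lesssim\|X\varphi\|_3+\|\varphi\|_4\lesssim1 .
\]
Next, apply $H$ to the identity $-(kt)^2\varphi=X^2\varphi-2\partial_sX\varphi+\partial_s^2\varphi$. Using \eqref{B0} and $H^2\varphi=w$, we find
\[
(kt)^2q=h^2w+B_0\varphi+2H\partial_sX\varphi-HX^2\varphi .
\]
By \eqref{red}, \eqref{three} and Lemma \ref{bounded}, the right hand side is bounded in $L^2$. This completes the proof of \eqref{dec}. The second and third terms tend to zero in $L^2$, and the limits of the other two give \eqref{asymk}.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
The statement on the spectrum is contained in Lemma \ref{LAP}. We have $\|f\|_{H^m(\T_\ell\times D)}^2\approx\sum_k\|f_k\|_m^2$ for functions with zero $x$-average. We also have $\|q_k\|_2\approx\|Hq_k\|_0$ and $\|p_k\|_1\lesssim\|q_k\|_0$. So (1) follows by summing \eqref{kato} and \eqref{dec} over $k\in\K$.

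For a function $f$ write $\widetilde f(t,x,y)=f(t,x+tU(y),y)$. By \eqref{Euler} and \eqref{rates},
\[
\|\partial_t\widetilde u\|_{L^2}\leq\|q\|_{L^2}+\|\nabla_{x,y}p\|_{L^2}\lesssim\langle t\rangle^{-2}\|u_0\|_{H^7}.
\]
Hence $\widetilde u$ converges in $L^2$ to a limit $u_\infty$, and \eqref{scat} holds. Moreover,
\begin{equation}\label{div}
\widetilde v\cdot\nabla U=\widetilde q,\qquad \Div_{x,y}\widetilde u=t\,\partial_x\widetilde q .
\end{equation}
Both right hand sides tend to zero in the sense of distributions. This proves (2).

For (3), define $\Theta$ and $\Theta_\sigma$ by their Fourier coefficients
\[
\Theta_k=\frac{w_{\infty,k}}{k^2|\nabla U|^2},\qquad \Theta_{\sigma,k}=-\frac{H_k\Psi_{\sigma,k}}{k^2}.
\]
Each term in \eqref{asymk} is bounded by $C\|q_{0,k}\|_7$. So \eqref{asym} follows by dominated convergence in $k$. By Lemma \ref{bounded}, $\Theta=0$ only if $q_0=0$.

The functions $\Theta_\sigma(x+t(U(y)-\sigma),y)$ tend weakly to zero, by the Riemann--Lebesgue lemma in the variable $s$. Hence $t^2\widetilde q\rightharpoonup\Theta$ in $L^2$, which gives the first bound in \eqref{lower}. By \eqref{div},
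\[
\Div_{x,y}\big[t(\widetilde u-u_\infty)\big]\longrightarrow\partial_x\Theta
\]
in the sense of distributions. If $t\|\widetilde u-u_\infty\|_{L^2}$ tended to zero along a sequence of times, we would get $\partial_x\Theta=0$, and so $\Theta=0$. This gives the second bound in \eqref{lower}. \qed

\subsection{Proof of Theorem \ref{thm2}}
Since $D$ is connected, $U_{nn}-U_{\tau\tau}$ has a constant strict sign in $D$. By \eqref{R}, $U_{nn}+U_{\tau\tau}$ is everywhere zero or of the same sign. So \eqref{flux} can hold only if $\varphi=0$ on $\Gamma_c$. By Lemma \ref{modes} and the Fredholm alternative, $I-S^\pm_{k,c}$ is invertible for all real $c$ and all real $k\neq0$. In particular there are no neutral modes, and $L_k$ has no real spectrum outside $[0,1]$.

It remains to exclude non-real spectrum. The operator $L_k$ has real coefficients and depends only on $k^2$, so it is enough to consider $k>0$ and $\Im c>0$. Fix $k_1>0$. By Lemma \ref{LAP}(i), there is $k_2>k_1$ such that $L_{k_2}$ has no spectrum outside $[0,1]$.

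On $H^1_0(D)$ with its usual norm, $L_k$ is norm continuous in $k\in[k_1,k_2]$. By Lemma \ref{Mc}, $S_{k,c}$ is jointly norm continuous in $k\in[k_1,k_2]$ and $c$ in the closed upper half plane. Choose $R>1+\sup_{k\in[k_1,k_2]}\|L_k\|$. By compactness there is $\epsilon\in(0,1)$ such that $I-S_{k,c}$ is invertible whenever
\[
k\in[k_1,k_2],\qquad|\Re c|\leq R,\qquad0\leq\Im c\leq\epsilon .
\]
By Lemma \ref{LAP}(i), for every $k\in[k_1,k_2]$ the boundary of the rectangle $\{|\Re c|\leq R,\ \epsilon\leq\Im c\leq R\}$ lies in the resolvent set of $L_k$. It encloses all the spectrum of $L_k$ in the open upper half plane.

The corresponding Riesz projection is norm continuous in $k$ and vanishes at $k=k_2$. A nonzero projection has norm at least $1$, so it vanishes for all $k\in[k_1,k_2]$. Thus $L_{k_1}$ has no spectrum in the open upper half plane. \qed

\appendix
\section{Two classes of examples}\label{app}

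\subsection{Sliding flow between convex cylinders}
Let $D_0$ and $D_1$ be smooth bounded convex domains in $\R^2$ with $\overline{D_0}\subset D_1$, and let $D=D_1\setminus\overline{D_0}$. Let $U$ be harmonic in $D$, with $U=\sigma$ on $\partial D_\sigma$. It is classical that the level curves of $U$ are strictly convex \cite{Lewis}. We include the short argument in the plane.

Let $f$ be a conformal map from an annulus $\{1<|z|<R\}$ onto $D$ which sends the inner boundary to the inner boundary. It is smooth up to the boundary, and $f'\neq0$ on the closed annulus. Since $U(f(z))=\log|z|/\log R$, condition \eqref{mono} holds. The curvature at $f(z)$ of the level curve through that point is
\[
\kappa=\frac{\Re\big(1+zf''(z)/f'(z)\big)}{|zf'(z)|}.
\]
The numerator is harmonic. It is nonnegative on both boundary circles by convexity, and it is not identically zero because each level curve has total curvature $2\pi$. By the maximum principle, $\kappa>0$ in $D$. Hence $U_{\tau\tau}=\kappa|\nabla U|>0$ and $U_{nn}=-U_{\tau\tau}$, so \eqref{R} holds.

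\subsection{Flows with prescribed level curves}
Let $V$ be any function satisfying \eqref{mono}. For $\lambda>0$ set $U=(e^{\lambda V}-1)/(e^\lambda-1)$. Then $U$ satisfies \eqref{mono} and has the same level curves as $V$. With $\mu=\lambda e^{\lambda V}/(e^\lambda-1)>0$, we have
\[
U_{nn}=\mu\big(V_{nn}+\lambda|\nabla V|^2\big),\qquad U_{\tau\tau}=\mu V_{\tau\tau}.
\]
So \eqref{R} holds as soon as $\lambda>\max_{\overline D}\big(|V_{nn}|+|V_{\tau\tau}|\big)/|\nabla V|^2$.

\end{document}
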